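# The Prasanna–Venkatesh action and a class number formula for Asai L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a cohomological cuspidal representation of $\mathrm{GL}_n$ of regular weight over any number field. Prasanna and Venkatesh let an exterior algebra act on the $\pi$-part of cohomology. We prove that this algebra has a rational form that preserves rational cohomology. For conjugate self-dual $\pi$ over a CM field, we express the determinant of this form through the residue of an Asai $L$-function. If the field contains an imaginary quadratic field, we show that the form consists of Beilinson regulators of higher Chow cycles.

## 1. Introduction

Silliman [Si] showed that the Eisenstein cohomology of a Hilbert modular variety is a non-split extension, classified by the units of the totally real field. The units play two roles there. They form the first homology of an arithmetic subgroup of $\mathrm{GL}_1$, and they form a motivic cohomology group.

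Prasanna and Venkatesh [PV] conjecture that this link persists for all tempered cohomological cuspidal representations. Harder's programme [Hd] seeks to construct the extensions predicted by Beilinson inside Eisenstein cohomology. We prove results on both problems for $\mathrm{GL}_n$, for all $n$.

### 1.1. Rationality

Let $E$ be a number field with $r_1$ real and $r_2$ complex places. Let $Y_n$ be the tower of spaces
$$\mathrm{GL}_n(E)\backslash \mathrm{GL}_n(\mathbb A_E)/\mathbb R_{>0}KK_f,\qquad K=O(n)^{r_1}\times U(n)^{r_2}.$$
Let $V_\pi$ be an irreducible algebraic representation of $\mathrm{Res}_{E/\mathbb Q}\mathrm{GL}_n$, twisted by a character $\varepsilon$ of the signs of $\det$ at the real places. Let $\pi$ be a cuspidal representation whose isotypic part $H^*_\pi\subset H^*(Y_n,V_\pi)$ is nonzero.

Throughout, $\pi$ has **regular weight**: the highest weight of $V_\pi$ satisfies $\mu_1>\dots>\mu_n$ at every embedding of $E$. Let $\Bbbk\subset\mathbb C$ be a field containing the conjugates of $E$ and the rationality field of $\pi_f$. Singular cohomology gives a $\Bbbk$-form $H^*_{\pi,\Bbbk}$ of $H^*_\pi$.

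The representation $\pi_\infty$ is induced from an essentially discrete series representation of a Levi subgroup with
$$m=r_1\lceil n/2\rceil+r_2n$$
blocks $\mathrm{GL}_2(\mathbb R)$, $\mathbb R^\times$ or $\mathbb C^\times$. Let $\mathfrak a=\mathbb C^m$ be the complexified Lie algebra of its split centre. The coordinate $\xi_i$ is $\log|\det|$ on the $i$-th block, for the normalized absolute value. Put $\xi=\sum\xi_i$ and $\mathfrak a_0=\ker\xi$.

Prasanna and Venkatesh define an action of $\bigwedge^*\mathfrak a_0^*$ on $H^*_\pi$, recalled in §2. It makes $H_\pi^*$ freely generated by its lowest degree $q$. Their conjecture says that the rational form of $\mathfrak a_0$ given by motivic cohomology preserves rational cohomology. Even the existence of some rational form with this property is a strong constraint on periods in all degrees.

**Theorem A.** *There is a unique $\Bbbk$-form $\Lambda_\pi$ of $\mathfrak a_0$ such that the action induces isomorphisms*
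$$\textstyle\bigwedge^j\Lambda_\pi^\vee\otimes H^q_{\pi,\Bbbk}\xrightarrow{\ \sim\ }H^{q+j}_{\pi,\Bbbk}\qquad(0\le j\le m-1).$$
*If $r_1\le1$ or $n$ is odd, then $\Lambda_\pi$ does not depend on $\varepsilon$.*

Write a basis of $\Lambda_\pi$ as the rows of an $(m-1)\times m$ matrix and delete one column. Call the determinant $\mathrm{Reg}(\pi)\in\mathbb C^\times/\Bbbk^\times$. For $n=1$ this is Dirichlet's regulator.

Twisting by an algebraic Hecke character does not change $\Lambda_\pi$, provided $\Bbbk$ contains its field of values. Indeed, twisting is cup product with a rational class of degree zero.

### 1.2. A class number formula

Now let $E$ be a CM field with maximal totally real subfield $E^+$, so that $m=n[E^+:\mathbb Q]$. Take $\Bbbk=\overline{\mathbb Q}$ and assume $m\ge2$. Suppose that $\pi=\tau|\det|^{(n-1)/2}$, where $\tau$ is unitary and the partial Asai $L$-function $L^S(s,\tau,\mathrm{As})$ has a pole at $s=1$. Up to algebraic twist, this is the usual class of conjugate self-dual cohomological representations; see [GHL].

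**Theorem B.**
$$\frac{\operatorname{Res}_{s=1}L^S(s,\tau,\mathrm{As})}{L^S(2,\tau,\mathrm{As})}\ \in\ \overline{\mathbb Q}^\times\cdot(2\pi\mathrm i)^{-m(n+3)/2}\,\mathrm{Reg}(\pi).$$

The point $s=1$ is not critical, while $s=2$ is. No auxiliary period appears in the formula.

For example, let $f$ be a non-CM newform of weight at least $3$. Let $E$ be imaginary quadratic with character $\eta$, and put $A_j=\mathrm{Sym}^{2j}f\otimes\det^{-j}\otimes\eta^j$. By [NT], we may take for $\tau$ a twist of $\mathrm{Sym}^{n-1}f_E$ with Asai $L$-function $\zeta(s)\prod_{j=1}^{n-1}L(s,A_j)$. Hence
$$\prod_{j=1}^{n-1}\frac{L^S(1,A_j)}{L^S(2,A_j)}\in\overline{\mathbb Q}^\times\cdot(2\pi\mathrm i)^{2-n(n+3)/2}\,\mathrm{Reg}(\pi).$$

### 1.3. Motivic classes

Keep the hypotheses of §1.2. The representation $\tau$ gives a residual representation $\Pi$ of $U(n,n)$, cohomological for a coefficient system $V$. Let $Y$ be the locally symmetric variety of $U(n,n)$ at a neat principal level where $\Pi$ has fixed vectors. Let $\mathfrak m$ be the maximal ideal of the spherical Hecke algebra attached to $\Pi$. Put
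$$r=m(n-1),\qquad k=r+2m-2.$$
Let $\mathsf M$ be the image of $H^k_c(Y,V)_{\mathfrak m}$ in $H^k(Y,V)_{\mathfrak m}$. It is a pure Hodge structure of weight $k$.

In §5 we define a nonzero $\overline{\mathbb Q}$-rational subspace $\mathsf U\subset H^r(Y,V)$ and an explicit map $\iota:\mathfrak a\otimes\mathsf U\to H^k(Y,V)$. If $\omega$ is the Lefschetz class, then
$$\iota((1,\dots,1)\otimes u)=\omega^{m-1}u/(m-1)!.$$
For $n=1$, $\iota(e_i\otimes u)$ is the product of $u$ with the class $\omega_i^*$ of [Si], up to normalization.

Let $X$ be a smooth projective toroidal compactification of a Kuga–Sato variety carrying $V$. For a suitable $p$ there is a natural surjection $\mathrm{pr}:H^{2p}(X)\to\mathsf M$ (§7.3). Let $\mathrm{reg}:\mathrm{CH}^{p+1}(X,1)\to H^{p,p}(X)$ be Beilinson's regulator, normalized by $\mathrm{reg}([C]\otimes a)=\log|a|\,[C]$.

**Theorem C.** *Suppose that $E$ contains an imaginary quadratic field. Then $\iota$ embeds $\mathfrak a\otimes\mathsf U$ in $\mathsf M^{k/2,k/2}$. For every $\lambda\in\Lambda_\pi$ and $u\in\mathsf U_{\overline{\mathbb Q}}$ there is a cycle $z\in\mathrm{CH}^{p+1}(X_{\overline{\mathbb Q}},1)\otimes\overline{\mathbb Q}$, supported on the boundary, with*
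$$\mathrm{pr}(\mathrm{reg}\,z)=\iota(\lambda\otimes u).$$

So $\mathrm{Reg}(\pi)$ is a determinant of Beilinson regulators of $m-1$ independent motivic classes. The same classes govern the rational cohomology of $\mathrm{GL}_n$ in every degree.

### 1.4. Earlier work and limits

The conjecture of [PV] is elementary for tori, and Theorem A is formal when $m\le2$. The evidence in [PV] relies on Beilinson's conjecture, combined with period formulas or analytic torsion. See [HP, GM] for further results on groups of small rank. I know of no earlier proof of Theorem A in arbitrary rank.

Grobner, Harris and Lapid [GHL] related the residue in Theorem B to a top-degree Whittaker period, without constructing motivic classes. For $n=2$ over $\mathbb Q$, regulator formulas come from the Rankin–Selberg classes introduced by Beilinson [Be]. That method supplies one class. See [ABH] for the present state of the problem in rank two.

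The case $n=1$ of Theorem C is a form of the results of Caspar [Cas] and Silliman [Si]. Looijenga [Lo2] found Tate extensions for $\mathcal A_g$. Bajpai and Cavicchi [BC] constructed candidate extensions on Picard surfaces. Residual classes were known to survive in their lowest degree [RS, Gr]; here we need a much higher degree.

Our method joins Silliman's calculation with Eisenstein forms to the principle of Harder and Raghuram [HR] that restriction to the boundary is rational.

We do not prove the full conjecture of [PV].

- For $n\ge2$, regularity excludes constant coefficients, the setting in which [PV] state it.
- We do not show that our cycles descend to $\mathbb Q$, are integral, or span motivic cohomology.
- Kottwitz's conjectural description of intersection cohomology identifies $\mathsf M$ with a sum of Artin–Tate twists of $\mathrm{Res}_{E^+/\mathbb Q}\mathrm{As}(\tau)$, which is a summand of the adjoint motive of $\pi$. We neither prove nor use this identification.

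Theorems A, B and C are unconditional.

## 2. An archimedean lemma

Let $G$ be a product of groups $\mathrm{GL}_N(\mathbb R)$, $\mathrm{GL}_N(\mathbb C)$ and $U(n,n)$, with Cartan involution $\theta$ and maximal compact subgroup $K$. Lie algebras are complexified. Given a finite-dimensional representation $V$, write $C^*(I)=C^*(\mathfrak g,K;I\otimes V)$, with cohomology $H^*(I)$.

Let $TA$ be a $\theta$-stable Cartan subgroup such that $Z_G(A)$ is a product of groups $\mathbb R^\times$, $\mathbb C^\times$ and $\mathrm{GL}_2(\mathbb R)$. Take a parabolic subgroup with this Levi factor, and replace each $\mathrm{GL}_2(\mathbb R)$ by its identity component. Call the result $Q=M_QN_Q$. Then $G=QK$ and $Q\cap K=T$.

Let $\delta$ be a representation of $M_Q$ that is a product of characters and twists of lowest weight discrete series. Write its infinitesimal character as $x+\nu$, with $x\in\mathfrak t^*$ and $\nu\in\mathfrak a^*$. Choose $x$ positive on the raising roots of $\delta$. Let $I(\nu)$ be the normalized induction of $\delta$.

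Regard $x$ as an element of $\mathfrak t$ by the trace form, and let $L$ be its centralizer. Then $B=L\cap Q$ is a Borel subgroup of $L$. Its half-sum of roots $\rho_L$ lies in $\mathfrak a^*$. Assume that $V$ is irreducible, that $V^*$ has infinitesimal character $x+\rho_L$, and that
$$\langle x+\rho_L,\alpha\rangle>0\quad\text{for every root with }\alpha(x)>0.\tag{1}$$
Define $r$ by $2r=\dim G/K-\dim L/(L\cap K)$.

**Lemma 1.**

*(a) There is a character $\Omega$ of $B$ with differential $\nu+\rho_L$, and an isomorphism of complexes*
$$C^{*+r}(I(\nu))\cong C^*(\mathfrak b,T;\Omega).$$
*Multiplication by a $Q$-invariant form on $G/K$ corresponds to multiplication by its restriction to $B/T=L/(L\cap K)$.*

*(b) Suppose that $T$ acts trivially on $\Omega$ and that $I(\rho_L)$ is a standard module. Let $J\subset I(-\rho_L)$ be its Langlands quotient. Then $C^*(J)$ has zero differential, and (a) identifies it with the $L$-invariant forms on $L/(L\cap K)$.*

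*Proof.* (a) Evaluation at the identity gives Shapiro's isomorphism
$$C^*(I(\nu))=\Bigl(\textstyle\bigwedge^*(\mathfrak q/\mathfrak t)^*\otimes\delta\otimes\mathbb C_{\rho_Q}\otimes V\Bigr)^T.$$
Decompose $\mathfrak q=\mathfrak q_-\oplus\mathfrak b\oplus\mathfrak q_+$ by the sign of the eigenvalues of $x$. Then $\dim\mathfrak q_+=r$. Let $\rho_+$ and $\rho_M$ be the half-sums of the roots of $G$ and of $M_Q$ that are positive on $x$.

The lowest $x$-eigenspace $\delta_0\subset\delta$ is a line of weight $x+\nu+\rho_M$. By (1), the lowest $x$-eigenspace $V_0\subset V$ is a line of weight $\rho_+-x$.

The sum of the roots in $\mathfrak q_+$ is $\rho_++\rho_M+\rho_Q-\rho_L$. On $\mathfrak t$ this holds because $\theta$ exchanges $\mathfrak n_Q$ with its opposite. On $\mathfrak a$ it holds because complex conjugation exchanges $\mathfrak q_+$ and $\mathfrak q_-$. Hence the line
$$\Omega=\det\mathfrak q_+^*\otimes\delta_0\otimes\mathbb C_{\rho_Q}\otimes V_0$$
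has weight $\nu+\rho_L$, which vanishes on $x$.

Thus $0$ is the lowest eigenvalue of $x$ on the tensor product above, and its eigenspace is $\bigwedge^*(\mathfrak b/\mathfrak t)^*\otimes\Omega$. All $T$-invariants lie in this eigenspace.

To compare differentials, evaluate $dc$ on elements of $\mathfrak b$ followed by a basis of $\mathfrak q_+$. Consider a term in which an element of $\mathfrak q_+$ acts on the values, or two such elements are bracketed. It leaves $c$ fewer than $r$ arguments in $\mathfrak q_+$, so it vanishes. The other terms make up the differential of $C^*(\mathfrak b,T;\Omega)$.

Finally, a monomial of $x$-weight zero in $\bigwedge^*(\mathfrak q/\mathfrak t)^*$ either lies in $\bigwedge^*(\mathfrak b/\mathfrak t)^*$ or has a factor in $\mathfrak q_+^*$. In the second case it kills $\Omega$.

(b) By [VZ, Theorem 6.16], and [Sp] for $\mathrm{GL}_N(\mathbb R)$, $J$ is the Vogan–Zuckerman module of the $\theta$-stable parabolic defined by $x$. Its cohomology is described in [VZ, §§3, 5]. The differential vanishes, and all cochains take values in the lowest $K$-type, whose top $x$-eigenspace is a line. Restriction to the top $x$-eigenspace of $\bigwedge^*(\mathfrak g/\mathfrak k)\otimes V^*$ identifies cochains with $(L\cap K)$-equivariant maps to that line.

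This is the restriction used in (a). Since $T$ meets every component of $L\cap K$ and acts trivially on $\Omega$, these maps are exactly the invariant forms. ∎

Apply (a) to $\pi_\infty$. After moving a power of $|\det|$ into $V_\pi$, we have $\pi_\infty=I(0)$ by purity [Cl], and $L=TA$. Therefore $H^*(\pi_\infty)=\bigwedge^*\mathfrak a^*\otimes\Omega$. The action of [PV, §3] is multiplication by the closed $Q$-invariant forms $\xi_i$. Dividing by $\mathbb R_{>0}$ replaces $\mathfrak a^*$ by $\mathfrak a_0^*=\mathfrak a^*/\mathbb C\xi$.

## 3. Eisenstein series

We use two groups, each with a maximal parabolic $P=MN$ and a family $I_s$ of normalized inductions.

- **(GL)** The group is $\mathrm{GL}_{2n}/E$, with $M=\mathrm{GL}_n\times\mathrm{GL}_n$ and $I_s=\mathrm{Ind}(\pi|\cdot|^s\boxtimes\pi|\cdot|^{-s})\otimes|\det|^{(1-n)/2}$.
- **(U)** The group is the quasi-split $U(n,n)/E^+$, with $M=\mathrm{GL}_n/E$ and $I_s=\mathrm{Ind}(\tau|\cdot|^s)$.

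Put $I^\pm=I_{\pm1/2}$. These are the unnormalized inductions of cuspidal representations $\sigma^\pm$ of $M$. In case (GL), $\sigma^-=\pi\boxtimes\pi|\cdot|^{1-n}$. In case (U), $\sigma^-=\pi$ and $\sigma^+=\pi|\cdot|$.

Put $\epsilon=s-\frac12$. Let $h$ be the logarithmic height for which the flat section through $f\in I^+$ is $e^{\epsilon h}f$.

At each embedding, the infinitesimal character of $I^\pm$ has the form $\{a_i\pm\frac12\}$ with integers $a_i$. Regularity gives $|a_i-a_j|\ge2$ for $i\ne j$. So it is the infinitesimal character of $V^*$ for an algebraic representation $V$, and (1) holds. In case (GL) we twist $V$ by $\varepsilon$, and take cochains relative to $\mathbb R_{>0}K$; the latter only removes the generator $d\log|\det|$.

Let $Y$ be the locally symmetric space. Let $\partial_P$ be the union of the open faces of type $P$ in its Borel–Serre compactification $\overline Y$. We use three standard facts.

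**(G1)** The Eisenstein series has a simple pole at $s=\frac12$. Its residue is a surjection $R:I^+\to\Pi$ onto the product of the local Langlands quotients. The constant term embeds $\Pi$ in $I^-$.

For (GL) see [MW1]. For (U) this follows from the constant term formula (5) below, since $\tau$ is conjugate self-dual and tempered at every place [Car].

**(G2)** The cohomology of $Y$ is the Lie algebra cohomology of the space of automorphic forms [Fr]. That space is a direct sum over cuspidal supports. The summand $\mathcal A$ containing $\Pi$ is spanned by the Laurent coefficients of our Eisenstein series at $s=\frac12$ [FS]. Taking the part of the constant term with exponent $+\frac12$ gives an exact sequence
$$0\to\Pi\to\mathcal A\to I^+[h]\to0.\tag{2}$$

Indeed, each element of $\mathcal A$ is the $\epsilon^0$-coefficient of the Eisenstein series of some $f(\epsilon)\in I^+[\epsilon^{\pm1}]$. Its image is the $\epsilon^0$-coefficient of $e^{\epsilon h}f(\epsilon)$. This vanishes exactly when $f(\epsilon)\in\epsilon I^+[\epsilon]$.

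**(G3)** The cohomology of $\partial_P$ is induced from $H^*(Y_M,H^*(\mathfrak n,V))$, compatibly with rational structures; see [HR]. By Kostant's theorem, each of $\sigma^\pm$ is cohomological for at most one constituent of $H^*(\mathfrak n,V)$. By [Fr, JS], its isotypic part is a direct summand consisting of cuspidal classes, and is the same with or without compact supports. This gives $\Bbbk$-rational summands
$$\mathcal B^*_\pm=H^*(I^\pm)/\bigl(dh\wedge H^{*-1}(I^\pm)\bigr)$$
of both $H^*(\partial_P,V)$ and $H_c^*(\partial_P,V)$.

The restriction $H^*(Y,V)\to\mathcal B^*_\pm$ is $\Bbbk$-rational. It is induced by the constant term, so it kills all other cuspidal supports.

We always choose $Q\subset P$. The Hochschild–Serre spectral sequence for $\mathfrak n\subset\mathfrak q$ is multiplicative. So multiplication by $\mathfrak a^*$ in Lemma 1 induces on $\mathcal B_\pm^*$ the Prasanna–Venkatesh action for $M$.

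## 4. Proof of Theorem A

We are in case (GL). The idea is that the residual representation realizes the coproduct of the exterior algebra geometrically.

**Step 1: the local image.** The element $x$ consists of two copies of the parameter of $\pi_\infty$. So $L$ has one factor for each of the $m$ blocks. This factor is $\mathrm{GL}_2(\mathbb R)$ for a block $\mathbb R^\times$, and $\mathrm{GL}_2(\mathbb C)$ otherwise. Let $\xi_i',\xi_i''$ be the coordinates from the two factors of $M$.

The cohomology of $C^*(\mathfrak b,\mathfrak t;\mathbb C)$ is the exterior algebra on the $\xi'_i,\xi''_i$, and it is detected by restriction to $A$. By Kostant's theorem, $V_\pi\boxtimes(V_\pi\otimes(N_{E/\mathbb Q}\det)^{n-1})$ occurs in $H^*(\mathfrak n,V)$. Hence $H^*(I^-)\neq0$, which forces $T$ to act trivially on $\Omega$. So Lemma 1(b) applies.

The $L$-invariant forms are generated by the forms $\xi_i'+\xi_i''$ and, for each complex factor, the volume form of hyperbolic $3$-space. These volume forms restrict to zero on $A$. Let
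$$\Delta:\textstyle\bigwedge^*\mathfrak a_0^*\to\bigwedge^*\mathfrak a_0^*\otimes\bigwedge^*\mathfrak a_0^*$$
be the map of graded algebras with $\Delta(\ell)=\ell\otimes1+1\otimes\ell$. We conclude that the image of $H^{r+j}(\Pi)$ in $\mathcal B_-^{r+j}$ is
$$\Pi_f\otimes\Delta\bigl(\textstyle\bigwedge^j\mathfrak a_0^*\bigr),\qquad\text{where }\Pi_f\subset I_f^-=\mathcal B^r_-.\tag{3}$$

**Step 2: this image is rational.** The cohomology of $C^*(\mathfrak b,\mathfrak t;\mathbb C_{2\rho_L})$ lies in its $\mathfrak a$-weight zero part. Every element of that part contains the top form of the nilradical of $\mathfrak b$, which has degree at least $m$.

So $H^{r+j}(I^+)=0$ for $j<m$. Filtering by the degree in $h$ gives the same vanishing for $I^+[h]$. By (2) and (G3), the space (3) is therefore the whole image of $H^{r+j}(Y,V)\to\mathcal B_-^{r+j}$ when $j<m$. In particular it is defined over $\Bbbk$.

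**Step 3: linear algebra.** Put
$$\Phi^j=\mathrm{Hom}_{\mathrm{GL}_n(\mathbb A_{E,f})}\bigl(H^q_{\pi,\Bbbk},H^{q+j}_{\pi,\Bbbk}\bigr).$$
By Schur's lemma this is a $\Bbbk$-form of $\bigwedge^j\mathfrak a_0^*$, and $\Phi^0=\Bbbk$. Define $\Psi^j$ in the same way for $\pi|\cdot|^{1-n}$. By the Künneth formula, the rational structure on $\mathcal B_-^{r+j}$ is
$$\mathcal B^r_{-,\Bbbk}\otimes\bigoplus_{a+b=j}\Phi^a\otimes\Psi^b.$$

If a tensor product of two nonzero subspaces is rational, then so is each factor. Hence $\Delta(\bigwedge^j\mathfrak a_0^*)$ is rational for $\bigoplus\Phi^a\otimes\Psi^b$. Its projections to the components $(j,0)$ and $(0,j)$ are rational maps, and both are inverse to $\Delta$. It follows that $\Phi^j=\Psi^j$ and
$$\Delta(\Phi^j)\subset\bigoplus_{a+b=j}\Phi^a\otimes\Phi^b.$$

Take the component $(j-1,1)$ and apply the wedge product. The composite is multiplication by $j$, so $\Phi^j\subset\Phi^{j-1}\wedge\Phi^1$. By induction and a count of dimensions, $\Phi^j=\bigwedge^j\Phi^1$.

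Thus $\Lambda_\pi=(\Phi^1)^\vee$ has the required property, and the case $j=1$ gives uniqueness.

Finally, twisting shows that $\Psi^j$ is the form attached to $\pi$ and the character $\varepsilon\cdot\mathrm{sgn}(N_{E/\mathbb Q}\det)^{n-1}$. So $\Phi^1=\Psi^1$ gives independence of $\varepsilon$ when $n$ is even and $r_1=1$. When $n$ is odd or $r_1=0$, only one $\varepsilon$ occurs. ∎

## 5. Residual classes on the unitary group

From now on we are in case (U), and "rational" means defined over $\overline{\mathbb Q}$. When a level is fixed, finite adelic representations stand for their fixed vectors.

### 5.1. The complex

Here $T$ is connected, $L=U(1,1)^m$, and $L/(L\cap K)$ is a product of $m$ upper half-planes with coordinates $z_i$. Put $y_i=\operatorname{Im}z_i$. We have $r=m(n-1)$ and $\dim_{\mathbb C}Y=r+m$. Set
$$\alpha_i=\frac{dz_i}{2\mathrm i\,y_i},\qquad \kappa_i=\bar\alpha_i\alpha_i.$$
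Then $\xi_i=\alpha_i+\bar\alpha_i$ and $dh=\xi$.

By Lemma 1, $C^{*+r}(I_{s,\infty})$ is the exterior algebra on the $\alpha_i,\bar\alpha_i$, with differential $d_s=d+(1+\epsilon)\xi\wedge$. It is the tensor product of $m$ copies of the complex
$$d_s1=(1+\epsilon)(\alpha+\bar\alpha),\qquad d_s\alpha=\epsilon\kappa,\qquad d_s\bar\alpha=-\epsilon\kappa.\tag{4}$$
This is the complex of weight two Hilbert Eisenstein series studied in [Si], now in $m$ variables.

Give $V$ its Hodge structure of weight zero. The Hodge circle lies in the derived group of $L$, so it acts trivially on $V_0$. It also acts trivially on the determinants of the $x$-positive parts of $\mathfrak g$ and $\mathfrak k$. Hence $\Omega$ has total Hodge type $(r/2,r/2)$. The Hodge type of a cochain is therefore its visible type in $\alpha,\bar\alpha$, shifted by $(r/2,r/2)$.

Let $\omega$ be the invariant Kähler form that restricts to $\sum\kappa_i/2\pi\mathrm i$. It is a rational multiple of the Chern form of the Hodge line bundle.

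For $J\subset\{1,\dots,m\}$, write $\alpha_J=\prod_{i\in J}\alpha_i$ and $\kappa_{\hat J}=\prod_{i\notin J}\kappa_i$. By (4), the classes of $\alpha_J\kappa_{\hat J}$ form a basis of $H^*(I^+_\infty)$. Modulo $\xi$, the classes of $\alpha_i\kappa_{\hat i}$ all coincide. Call this class $t$. The top degree of $\mathcal B_+^*$ is
$$\mathcal B_+^{k+1}=t\cdot I_f^+.$$

For a cochain $c$ and $f\in I_f^+$, expand the Eisenstein form as
$$\mathrm{Eis}_s(cf)=\epsilon^{-1}R(cf)+\mathrm{Eis}(cf)+O(\epsilon).$$
By meromorphic continuation, $d\,\mathrm{Eis}_s(cf)=\mathrm{Eis}_s((d_sc)f)$.

**Lemma 2.**

*(a) The forms $R(1\cdot f)$ identify $\Pi_f$ with $H^r(\Pi)$. The forms $R(\kappa_{\hat i}f)$ identify $\mathbb C^m\otimes\Pi_f$ with $H^k(\Pi)$.*

*(b) If $|J|\ge2$, then $\mathrm{Eis}(\alpha_J\kappa_{\hat J}f)$ and $\mathrm{Eis}(\bar\alpha_J\kappa_{\hat J}f)$ are closed.*

*(c) The maps $H^j(\Pi)\to H^j(Y,V)$ are injective for $j=r$ and $j=k$.*

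*Proof.* (a) By Lemma 1(b), $C^*(\Pi_\infty)$ has zero differential and only Hodge types $(a,a)$. It has dimension $1$ in degree $r$ and dimension $m$ in degree $k$. The map $C^*(I^+)\to C^*(\Pi)$ is onto and preserves types.

The monomials of the relevant type in degree $k$ are the $\kappa_{\hat i}$ and the $\alpha_i\bar\alpha_j\kappa_{\widehat{ij}}$ with $i\neq j$. The latter is a Hodge component of $d_{1/2}(\bar\alpha_j\kappa_{\widehat{ij}})$, so it maps to zero. This proves (a).

(b) Each of these cochains $c$ satisfies $d_sc=\epsilon\,\xi c$. Hence $d\,\mathrm{Eis}(cf)=R(\xi cf)$. The visible type of $\xi c$ is $(m,m-|J|+1)$ or its conjugate, so this residue vanishes.

(c) Use (2). For $j=r$ there is nothing to prove, as the cochains of $I^+[h]$ begin in degree $r$.

The differential on $C^*(I^+[h])$ is $d_{1/2}+\xi\,\partial/\partial h$, and $H^*(I^+)$ is free over $\bigwedge^*(\mathbb C\xi)$. Filtering by the degree in $h$ gives
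$$H^*(I^+[h])=H^*(I^+)/\xi H^{*-1}(I^+).$$
In degree $k-1$ this space is spanned by the classes of $\alpha_J\kappa_{\hat J}f$ with $|J|=3$. By (b) they lift to $H^{k-1}(\mathcal A)$. So the connecting map to $H^k(\Pi)$ is zero. ∎

Let $\mathsf U$ be the image of $H^r(\Pi)$ in $H^r(Y,V)$. Define
$$u(f)=(2\pi\mathrm i)^m[R(1\cdot f)],\qquad \iota(\lambda\otimes u(f))=2\pi\mathrm i\sum_i\lambda_i[R(\kappa_{\hat i}f)].$$
By Lemma 2, $\iota$ is well defined and injective. Lemma 1(a) gives the formula for $\iota((1,\dots,1)\otimes u)$ stated in §1.3.

### 5.2. Rationality of the residue

We use Zucker's conjecture, proved in [Lo1, SS]. It identifies $H^*_{(2)}(Y,V)$ with the intersection cohomology of the Baily–Borel compactification $Y^*$. This gives $H^*_{(2)}$ a rational structure for which the maps $H_c^*\to H^*_{(2)}\to H^*$ are rational.

Multiplication by $\omega$ is also rational. It is cup product with a rational ample class on $Y^*$, because $\omega$ differs from a multiple of a Fubini–Study form by the differential of a bounded form. By [BoC], $H^*_{(2)}$ consists of the harmonic forms in the discrete spectrum.

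**Lemma 3.** *The map $\mathcal B_+^{k+1}\to H^r(Y,V)$, $tf\mapsto u(f)$, is rational. In particular $\mathsf U$ is rational.*

*Proof.* Consider the rational map
$$\gamma:\mathcal B_+^{k+1}\subset H_c^{k+1}(\partial_P,V)\to H_c^{k+2}(Y,V)\to H^{k+2}_{(2)}(Y,V).$$
We compute it with a pseudo-Eisenstein form, as in [RS]. Let $\beta=\alpha_1\kappa_{\hat1}f$, a closed cuspidal form representing $tf$. Choose $\varphi\in C_c^\infty(\mathbb R)$ with integral $1$. Let $\Theta$ be the sum, over $P(E^+)\backslash U(n,n)(E^+)$, of the translates of
$$\varphi(h)\,dh\wedge\beta=\varphi(h)\,\kappa_1\cdots\kappa_mf.$$

Let $\eta$ be a square-integrable harmonic $V^*$-valued $r$-form. Stokes' theorem and unfolding give
$$\langle\gamma(tf),\eta\rangle=\pm\int_{\partial_P}\beta\wedge\eta=\pm\int_Y\Theta\wedge\eta.$$

Put $\hat\varphi(s)=\int\varphi(h)e^{-\epsilon h}dh$. Mellin inversion gives
$$\Theta=\frac1{2\pi\mathrm i}\int_{\operatorname{Re}s\gg0}\hat\varphi(s)\,\mathrm{Eis}_s(\kappa_1\cdots\kappa_mf)\,ds.$$
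By Langlands' spectral decomposition [MW2], the discrete part of $\Theta$ is the sum of the residues in $\operatorname{Re}s>0$. Only $s=\frac12$ has the infinitesimal character needed to pair with $\eta$, and $\hat\varphi(\frac12)=1$. Therefore
$$\pm\gamma(tf)=R(\kappa_1\cdots\kappa_mf)=\frac{\omega^m}{m!}\,(2\pi\mathrm i)^mR(1\cdot f).$$

By hard Lefschetz, $\omega^m:H^r_{(2)}\to H^{k+2}_{(2)}$ is a rational isomorphism. Invert it and map to $H^r(Y,V)$. ∎

## 6. Proof of Theorem B

We compare Lemma 3 with the constant term of the residue. Enlarging $S$ changes the quotient in the theorem by an element of $\overline{\mathbb Q}^\times$.

**Algebraic vectors.** The representations $\pi_\infty$ and $I_\infty^\pm$ are principal series. Call a vector *algebraic* if its restriction to the maximal compact subgroup is a polynomial with algebraic coefficients. Choose an algebraic generator of $\Omega$. The isomorphisms of Shapiro, Kostant and Lemma 1 respect these structures, and $\alpha_i,\bar\alpha_i$ are algebraic.

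Normalize the $\overline{\mathbb Q}$-form of $\pi_f$ so that algebraic cochains give the rational classes in $H^q_\pi$. The same then holds for $\pi|\cdot|$. We obtain $\overline{\mathbb Q}$-forms of $I_f^\pm$. The rational classes in $\mathcal B_-^r$ are the $1\cdot f$ with $f$ algebraic. The rational classes in $\mathcal B_+^{r+m}$ are the $\alpha_1\cdots\alpha_mf$ with $f$ algebraic.

The line $\bigwedge^{m-1}\Lambda_\pi^\vee$ is spanned by $\mathrm{Reg}(\pi)^{-1}\xi_2\cdots\xi_m$. By Theorem A, $\mathrm{Reg}(\pi)^{-1}tf$ is therefore rational for algebraic $f$. Let $M(s)$ be the global intertwining operator. Apply Lemma 3 and restrict to $\mathcal B^r_-$. This shows that
$$(2\pi\mathrm i)^m\,\mathrm{Reg}(\pi)^{-1}\operatorname{Res}_{s=1/2}M(s)(1\cdot f)\tag{$*$}$$
is algebraic. By Lemma 2(a) and (G1), we can choose $f$ so that it is nonzero.

**The intertwining operator.** On vectors spherical outside $S$, the Gindikin–Karpelevich formula reads
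$$M(s)=\frac{L^S(2s,\tau,\mathrm{As})}{L^S(2s+1,\tau,\mathrm{As})}\;\vartheta\circ\bigotimes_{v\in S}M_v(s).\tag{5}$$
Here $\vartheta$ is induced by the involution $\phi(g)\mapsto\phi({}^t\bar g^{-1})$ of the space of $\tau$. The local integrals $M_v(\frac12)$ converge absolutely, since $\tau$ is tempered. We examine the factors in turn.

A $\overline{\mathbb Q}$-form of an irreducible admissible module is unique up to a scalar. So $\vartheta$ multiplies our form of $\tau$ by a scalar. Since $\vartheta^2=1$, that scalar is algebraic.

At a finite place, $\mathrm{Hom}(I_v^+,I_v^-)$ is a line, by the Langlands classification. Hence $M_v(\frac12)$ is a multiple of an algebraic operator. On an algebraic section supported in the big cell, its value at the identity is a finite sum of algebraic vectors, and this sum can be made nonzero. So $M_v(\frac12)$ is algebraic.

At an infinite place, $M_v(\frac12)$ is a product of rank one operators, one for each of the $n(n+1)/2$ restricted roots in $N$. The inducing characters are algebraic. On algebraic vectors, each rank one operator is therefore given by convergent integrals
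$$\int_{\mathbb R}\frac{P(a)\,da}{(1+a^2)^e}\qquad\text{or}\qquad\int_{\mathbb C}\frac{P(z,\bar z)\,|dz\,d\bar z|}{(1+|z|^2)^e},$$
where $e\in\mathbb Z$ and $P$ is a polynomial with algebraic coefficients. These integrals lie in $2\pi\mathrm i\,\overline{\mathbb Q}$, by residues in the first case and beta integrals in the second.

The global measure on $N(\mathbb A)$ differs from the product of the standard local measures by an algebraic factor. Thus $\operatorname{Res}_{s=1/2}M(s)$ is an algebraic operator multiplied by
$$(2\pi\mathrm i)^{m(n+1)/2}\,\frac{\operatorname{Res}_{s=1}L^S(s,\tau,\mathrm{As})}{L^S(2,\tau,\mathrm{As})}.$$
Substituting this into $(*)$ proves the theorem. ∎

## 7. Proof of Theorem C

Assume now that $E$ contains an imaginary quadratic field.

### 7.1. The boundary

Let $\partial'$ be the complement of $\partial_P$ in the boundary of $\overline Y$.

**Lemma 4.** *We have $H^*(\partial',V)_{\mathfrak m}=0$ and $H^*(\partial\overline Y,V)_{\mathfrak m}=\mathcal B^*_+\oplus\mathcal B^*_-$.*

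*Proof.* The base change of the eigensystem $\mathfrak m$ is $\tau|\cdot|^{1/2}\boxplus\tau|\cdot|^{-1/2}$.

Every eigensystem in the cohomology of $\mathrm{GL}_a$, with or without supports, is that of an isobaric automorphic representation [Fr]. Every eigensystem in the cohomology of $U(l,l)$ has an isobaric base change. For interior cohomology this is Shin's theorem on square-integrable cohomological representations [HLTT, Theorem 1.2], which uses our hypothesis on $E$. The remaining eigensystems come from the boundary and are covered by induction on $l$.

The Levi subgroup of a face not of type $P$ has a factor $\mathrm{GL}_a$ with $0<a<n$. The base change of any of its eigensystems therefore has a cuspidal constituent of rank less than $n$. Isobaric decompositions are unique [JS], so $\mathfrak m$ does not occur on such a face. The same uniqueness shows that only $\sigma^\pm$ contribute on $\partial_P$. ∎

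The space $\mathcal B_-^*$ lies in degrees at most $r+m-1<k$. Put $\mathcal H=H^k(Y,V)_{\mathfrak m}$. Lemmas 2(b) and 4 give a rational exact sequence
$$0\to\mathsf M\to\mathcal H\to\mathcal B_+^k\to0.\tag{6}$$
Residual forms have no constant term of exponent $+\frac12$, so $\iota$ takes values in $\mathsf M$.

### 7.2. The extension class

We use two facts of Hodge theory.

**(H1)** A closed form with automorphic coefficients and total Hodge type $(a,b)$ has its class in $F^a\cap\overline F^b$.

Indeed, the Dolbeault complexes of forms of uniformly moderate growth resolve the canonical extensions of automorphic vector bundles [Ha]. So the de Rham complex of such forms is filtered quasi-isomorphic to the logarithmic de Rham complex; see also [HZ]. The statement for $\overline F$ follows by conjugation.

**(H2)** Restriction to $H^*(\partial_P,V)$ is a morphism of mixed Hodge structures. If $\mathrm{diag}(a1_n,a^{-1}1_n)$ acts on a constituent of $H^*(\mathfrak n,V)$ by $a^{-w}$, then the contribution of that constituent has pure type $(w/2,w/2)$ [BW].

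For $a>0$, this element acts on $\sigma^+$ by $a^{m(n+1)}=a^{k+2}$. Hence $\mathcal B_+^k$ has type $(k/2+1,k/2+1)$. By (H1), $\iota$ lands in $\mathsf M^{k/2,k/2}$. This proves the first assertion of Theorem C.

Consider any mixed Hodge structure with weights $2p$ and $2p+2$ whose top quotient has type $(p+1,p+1)$. Given a class $\beta$, choose $\beta_F\in F^{p+1}$ and $\beta_{\overline F}\in\overline F^{p+1}$ congruent to $\beta$ modulo $W_{2p}$. Define
$$e(\beta)=(\beta_F-\beta_{\overline F})^{p,p}\in W_{2p}.$$
This is well defined and functorial, and depends only on $\beta$ modulo $W_{2p}$.

Sending $b$ to the map $\ell\mapsto\ell b$ identifies $\mathcal B_+^k$ with $\mathfrak a_0\otimes\mathcal B_+^{k+1}$. By Theorem A, this identification is rational for the form $\Lambda_\pi$.

**Proposition 5.** *In the extension (6), for all $\lambda\in\mathfrak a_0$,*
$$2\pi\mathrm i\;e(\lambda\otimes tf)=-\iota(\lambda\otimes u(f)).$$

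*Proof.* For $i\ne j$, put $c=\alpha_i\alpha_j\kappa_{\widehat{ij}}$ and $c'=\bar\alpha_i\bar\alpha_j\kappa_{\widehat{ij}}$. We have
$$\xi_ic=\alpha_j\kappa_{\hat j},\qquad \xi_jc=-\alpha_i\kappa_{\hat i},\qquad \xi_lc=0\quad(l\ne i,j).$$
So $cf$ represents $(e_i-e_j)\otimes tf$. A direct calculation from (4) gives
$$d_s\bigl((\alpha_j+\bar\alpha_i)\kappa_{\widehat{ij}}\bigr)=(1+\epsilon)(c-c')+\epsilon(\kappa_{\hat i}-\kappa_{\hat j}).$$
Divide by $1+\epsilon$, apply $\mathrm{Eis}_s$, and take the coefficient of $\epsilon^0$. In cohomology this gives
$$[\mathrm{Eis}(cf)]-[\mathrm{Eis}(c'f)]=-[R(\kappa_{\hat i}f)]+[R(\kappa_{\hat j}f)].$$

The two classes on the left both lift $(e_i-e_j)\otimes tf$. By (H1) they lie in $F^{k/2+1}$ and $\overline F^{k/2+1}$ respectively. The vectors $e_i-e_j$ span $\mathfrak a_0$, so the proposition follows. ∎

### 7.3. Higher Chow cycles

The next lemma replaces the circles of projective lines in [Si]. Its first half follows Totaro [To].

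**Lemma 6.** *Let $X$ be smooth and projective over $\overline{\mathbb Q}$. Let $Z\subset X$ be a closed subset with a finite stratification by tori, and put $U=X\setminus Z$. For every $\beta\in W_{2p+2}H^{2p}(U,\mathbb Q)$ there is $z\in\mathrm{CH}^{p+1}(X,1)_{\mathbb Q}$, supported on $Z$, with*
$$\mathrm{reg}(z)|_U=2\pi\mathrm i\,e(\beta).$$

*Proof.* For every $a$, the cycle maps
$$\mathrm{CH}_a(Z)_{\mathbb Q}\to\mathrm{gr}^W_{-2a}H^{BM}_{2a}(Z),\qquad \mathrm{CH}_a(Z,1)_{\mathbb Q}\to\mathrm{gr}^W_{-2a}H^{BM}_{2a+1}(Z)$$
are respectively bijective and surjective. For a torus, the targets are spanned by the fundamental class and by the classes of characters. The general case follows by induction on the strata, from the localization sequences and the five lemma.

Take $a=\dim X-p-1$. The group $H^{2p+1}_Z(X)=H^{BM}_{2a+1}(Z)(-\dim X)$ is mixed Tate with weights at least $2p+1$. Its weights are therefore at least $2p+2$. It follows that $e(\beta)$ is defined, and that the residue of $\beta$ is the class of some $z\in\mathrm{CH}_a(Z,1)_{\mathbb Q}$.

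Push $z$ forward to $X$. Its regulator lies in $\mathrm{Ext}^1(\mathbb R,H^{2p}(X)(p+1))$. Regulators commute with localization [Ja, §9]; see also the first appendix of [Si]. So the image of this class in $\mathrm{Ext}^1(\mathbb R,W_{2p}H^{2p}(U)(p+1))$ is, up to sign, the pullback along the residue of $\beta$ of
$$0\to W_{2p}H^{2p}(U)\to H^{2p}(U)\to H_Z^{2p+1}(X).$$

The class of that real extension is $\frac12(2\pi\mathrm i)^{p+1}e(\beta)$. Our normalization of $\mathrm{reg}$ divides by $(2\pi\mathrm i)^p$. Replacing $z$ by $\pm2z$ finishes the proof. ∎

The variety $Y$ is a union of components of a PEL Shimura variety. The standard representation of the unitary group over $\mathbb Q$ is faithful and self-dual, and $-1$ acts trivially on $V$. Hence $V$ occurs in an even tensor power of it, say of degree $2c$.

Let $Y'\to Y$ be the $2c$-fold fibre power of the universal abelian scheme, and put $p=k/2+c$. Then $\mathcal H(-c)$ is a rational direct summand of the mixed Hodge structure $H^{2p}(Y')$.

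Let $X$ be a smooth projective toroidal compactification of $Y'$ over $\overline{\mathbb Q}$ [Pi]. Restriction to $Y'$, followed by projection to $\mathcal H$, maps $H^{2p}(X)$ onto $W_k\mathcal H=\mathsf M$. This is the map $\mathrm{pr}$.

The variety $X$ maps to $Y^*$. Let $Z$ be the preimage of the zero-dimensional cusps. The abelian scheme degenerates totally at these cusps, so the strata of $Z$ are tori [Pi].

**Lemma 7.** *The map $W_{2p+2}H^{2p}(X\setminus Z)\to\mathcal H(-c)$ is surjective.*

*Proof.* By Lemma 4, each class in $\mathcal H$ comes from $H^k(\overline Y,\partial';V)$. It is therefore represented by a cocycle with compact support in $Y\cup\partial_P$.

The continuous map $\overline Y\to Y^*$ of [Zu] sends $\partial_P$ to the zero-dimensional cusps. So the support of the cocycle in $Y$ is closed in the complement of those cusps in $Y^*$. Its preimage in $Y'$ is closed in $X\setminus Z$. Hence the corresponding class on $Y'$ extends by zero to $X\setminus Z$.

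Thus $H^{2p}(X\setminus Z)\to\mathcal H(-c)$ is surjective. The target has weights at most $2p+2$, and morphisms of mixed Hodge structures are strict for the weight filtration. ∎

Now let $\lambda\in\Lambda_\pi$ and $u\in\mathsf U_{\overline{\mathbb Q}}$. By Lemma 3 we can write $u=u(f)$ with $tf$ rational. By Theorem A, the class $-\lambda\otimes tf\in\mathcal B_+^k$ is rational. By (6) and Lemma 7, it lifts to a class $\beta\in W_{2p+2}H^{2p}(X\setminus Z,\overline{\mathbb Q})$.

Lemma 6, extended $\overline{\mathbb Q}$-linearly, gives a cycle $z$ supported on $Z$. By the functoriality of $e$ and Proposition 5,
$$\mathrm{pr}(\mathrm{reg}\,z)=2\pi\mathrm i\;e(-\lambda\otimes tf)=\iota(\lambda\otimes u).$$
This proves Theorem C. ∎

## References

- [ABH] L. A'Campo, H. Bekki, A. Horawa, *On a rank-two case of Beilinson's conjecture*, arXiv:2612.03407.
- [BC] J. Bajpai, M. Cavicchi, *Bloch–Beilinson conjectures for Hecke characters and Eisenstein cohomology of Picard surfaces*, arXiv:2203.16435.
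- [Be] A. Beilinson, *Higher regulators and values of L-functions*, J. Soviet Math. 30 (1985).
- [BoC] A. Borel, W. Casselman, *$L^2$-cohomology of locally symmetric manifolds of finite volume*, Duke Math. J. 50 (1983).
- [BW] J. I. Burgos, J. Wildeshaus, *Hodge modules on Shimura varieties and their higher direct images in the Baily–Borel compactification*, Ann. Sci. ENS 37 (2004).
- [Car] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012).
- [Cas] A. Caspar, *Realisations of Kummer–Chern–Eisenstein motives*, arXiv:math/0405324.
- [Cl] L. Clozel, *Motifs et formes automorphes*, in Automorphic forms, Shimura varieties, and L-functions I (1990).
- [Fr] J. Franke, *Harmonic analysis in weighted $L_2$-spaces*, Ann. Sci. ENS 31 (1998).
- [FS] J. Franke, J. Schwermer, *A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups*, Math. Ann. 311 (1998).
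- [GHL] H. Grobner, M. Harris, E. Lapid, *Whittaker rational structures and special values of the Asai L-function*, arXiv:1408.1840.
- [GM] X. Guitart, S. Molina, *Periods of modular forms and applications to the conjectures of Oda and of Prasanna–Venkatesh*, arXiv:2507.05021.
- [Gr] H. Grobner, *On the residual Eisenstein cohomology of unitary groups*, arXiv:2608.15947.
- [Ha] M. Harris, *Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes*, J. Differential Geom. 32 (1990).
- [Hd] G. Harder, *Eisensteinkohomologie und die Konstruktion gemischter Motive*, Lecture Notes in Math. 1562.
- [HLTT] M. Harris, K.-W. Lan, R. Taylor, J. Thorne, *On the rigid cohomology of certain Shimura varieties*, arXiv:1411.6717.
- [HP] A. Horawa, K. Prasanna, *Motivic action for Siegel modular forms*, arXiv:2307.04115.
- [HR] G. Harder, A. Raghuram, *Eisenstein cohomology for $\mathrm{GL}_N$ and the special values of Rankin–Selberg L-functions*, Ann. of Math. Studies 203.
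- [HZ] M. Harris, S. Zucker, *Boundary cohomology of Shimura varieties III*, Mém. SMF 85 (2001).
- [Ja] U. Jannsen, *Mixed motives and algebraic K-theory*, Lecture Notes in Math. 1400.
- [JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic forms II*, Amer. J. Math. 103 (1981).
- [Lo1] E. Looijenga, *$L^2$-cohomology of locally symmetric varieties*, Compositio Math. 67 (1988).
- [Lo2] E. Looijenga, *Goresky–Pardon lifts of Chern classes and associated Tate extensions*, arXiv:1510.04103.
- [MW1] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de GL(n)*, Ann. Sci. ENS 22 (1989).
- [MW2] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge Univ. Press, 1995.
- [NT] J. Newton, J. Thorne, *Symmetric power functoriality for holomorphic modular forms II*, Publ. Math. IHÉS 134 (2021).
- [Pi] R. Pink, *Arithmetical compactification of mixed Shimura varieties*, Bonner Math. Schriften 209 (1990).
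- [PV] K. Prasanna, A. Venkatesh, *Automorphic cohomology, motivic cohomology, and the adjoint L-function*, arXiv:1609.06370.
- [RS] J. Rohlfs, B. Speh, *Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes*, in On certain L-functions (2011).
- [Si] J. Silliman, *Irrational periods of Hilbert Eisenstein series via toroidal compactification*, arXiv:2002.11033.
- [Sp] B. Speh, *Unitary representations of $\mathrm{GL}(n,\mathbb R)$ with nontrivial $(\mathfrak g,K)$-cohomology*, Invent. Math. 71 (1983).
- [SS] L. Saper, M. Stern, *$L_2$-cohomology of arithmetic varieties*, Ann. of Math. 132 (1990).
- [To] B. Totaro, *Chow groups, Chow cohomology, and linear varieties*, Forum Math. Sigma 2 (2014).
- [VZ] D. Vogan, G. Zuckerman, *Unitary representations with nonzero cohomology*, Compositio Math. 53 (1984).
- [Zu] S. Zucker, *Satake compactifications*, Comment. Math. Helv. 58 (1983).
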